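\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\PR}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\Delta}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cl}{\operatorname{cl}}

\newtheorem*{LLAC}{The List Linear Arboricity Conjecture (LLAC)}
\newtheorem*{LLL}{Lov\'asz Local Lemma}
\newtheorem*{CB}{Chernoff's Bound}
\newtheorem*{SI}{\v{S}id\'ak's Inequality}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}

\title{\bf A Polylogarithmic Error Term for List Linear Arboricity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The List Linear Arboricity Conjecture asserts that the list linear arboricity of a graph with maximum degree $\D$ equals its linear arboricity and is at most $\lceil\frac{\D+1}{2}\rceil$. Kim and Postle proved the upper bound asymptotically, and Lang and Postle reduced the error term to $O(\sqrt{\D}\log^4\D)$. We prove that lists of size $\frac{\D}{2}+(\log\D)^{O(1)}$ suffice, and we obtain the corresponding bound for digraphs. We also show that the conjectured equality is false for every even $\D\ge4$.
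\end{abstract}

\section{Introduction}
All graphs are finite and simple. A \emph{linear forest} is a disjoint union of paths, and the \emph{linear arboricity} $la(G)$ is the least number of linear forests that partition $E(G)$. Akiyama, Exoo and Harary~\cite{AEH} conjectured that $la(G)\le\lceil\frac{\D+1}{2}\rceil$ when $G$ has maximum degree $\D$. Alon~\cite{Alon} proved this asymptotically. The error term was subsequently reduced, notably in~\cite{FFJ,LP,CDG}, and a recent preprint~\cite{LAC} announces a proof for all large $\D$.

Much less is known for lists. Given a list $L(e)$ of colors for each edge $e$, a \emph{linear $L$-coloring} gives each edge a color from its list so that every color class is a linear forest. The \emph{list linear arboricity} $lla(G)$ is the least $k$ such that a linear $L$-coloring exists whenever all lists have size at least $k$. The following conjecture is due to An and Wu (see~\cite{AW,KP}).

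\begin{LLAC}
If $G$ has maximum degree $\D$, then $\lceil\frac{\D}{2}\rceil\le la(G)=lla(G)\le\lceil\frac{\D+1}{2}\rceil$.
\end{LLAC}

Kim and Postle~\cite{KP} proved that $lla(G)\le(1+o(1))\frac{\D}{2}$. To our knowledge, the best bound since then is the following.

\begin{THM}[Lang and Postle~\cite{LP}]\label{THM:LP}
If $G$ has maximum degree $\D$ and $\D$ is sufficiently large, then $lla(G)\le\frac{\D}{2}+3\sqrt{\D}\log^4\D$.
\end{THM}

Shi and Hu~\cite{SH} extended Theorem~\ref{THM:LP} to digraphs, with an error term of the same order. Here a digraph has no loops or parallel arcs but may have cycles of length two, and each color class must be a disjoint union of directed paths. Our main theorem makes the error term polylogarithmic.

\begin{THM}\label{THM:main}
There is an absolute constant $C$ such that the following holds for all sufficiently large $k$. If $D$ is a digraph with all in-degrees and out-degrees at most $k$, and every arc has a list of at least $k+\log^Ck$ colors, then $D$ has a linear $L$-coloring.
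\end{THM}

Every graph has an orientation with all in-degrees and out-degrees at most $\lceil\frac{\D}{2}\rceil$, so we obtain the following.

\begin{COR}\label{COR:main}
Every graph $G$ with maximum degree $\D\ge3$ satisfies $lla(G)\le\frac{\D}{2}+O\big((\log\D)^{C}\big)$.
\end{COR}

Our second result is that the LLAC, as stated, is false.

\begin{THM}\label{THM:counter}
For every even $\D\ge4$, there is a graph $G$ with maximum degree $\D$ such that $la(G)=\frac{\D}{2}<lla(G)$.
\end{THM}

\subsection{What remains open}
We neither prove nor refute the inequality $lla(G)\le\lceil\frac{\D+1}{2}\rceil$, and we have not optimized $C$. Kim and Postle proved their asymptotic bound under a weaker hypothesis, which bounds only the number of edges at a vertex whose lists contain any one color. Our proof uses the bound on the degrees themselves, so we do not obtain a polylogarithmic error term under that hypothesis.

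\section{Outline and Proof of Theorem~\ref{THM:main}}\label{SEC:proof}
Until Section~\ref{SEC:counter}, $k$ is sufficiently large and $D$ is as in Theorem~\ref{THM:main}. The arc $uv$ has \emph{tail} $u$ and \emph{head} $v$, and $N^-(v)$ is the set of in-neighbors of $v$. Logarithms are natural.

\subsection{The earlier approach and its difficulties}
Following Kahn~\cite{Kahn} and Molloy and Reed~\cite{MR}, the proofs in~\cite{KP,LP} reserve some colors at each vertex, color most edges randomly without them, and finish with colors reserved at both ends of an edge. This plan loses about $\sqrt k$ colors for three separate reasons.
\begin{itemize}
\item[(1)] If vertices reserve colors independently, each must reserve about $\sqrt k$ colors from a list before neighbors share one.
\item[(2)] Random choices make degrees fluctuate by about $\sqrt k$.
\item[(3)] Once both ends of an edge have only $\sqrt k$ colors left, they may have none in common.
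\end{itemize}

\subsection{Overcoming the difficulties}
For (1), we reserve colors in a highly correlated way. The next lemma is proved in Section~\ref{SEC:reserve}.

\begin{LEM}\label{LEM:RES}
Let $\log^2k\le t\le k/2$, and suppose that all lists have the same size $\ell\ge k$. There are sets of colors $R(v)$, $v\in V(D)$, such that every arc $e=uv$ satisfies
\[
|L(e)\cap R(u)\cap R(v)|\ge t\quad\text{and}\quad|L(e)\cap(R(u)\cup R(v))|\le30t\log k.
\]
\end{LEM}

For (2), we maintain a fractional coloring and make our choices by discrepancy theory. A choice perturbs the constraints by about $k^{-1/2}$. We repair this by rescaling the weights once, and we make the choice so that the error left after the repair is only about $1/k$.

For (3), we process the tails in batches. When a fraction $p$ of the tails remains, their arcs still have about $pk$ usable colors, rather than $p^2k$. The price is that such a tail is left with about $1/p$ uncolored arcs. To remove these afterwards, we need to know that the unused colors are well distributed.

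Suppose that all lists have size $k+1$. For an arc $e=uv$ and a color $c$, define
\[
\delta(u,c)=1-\frac{|\{w:c\in L(uw)\}|}{k+1},\qquad
s_e=\sum_{c\in L(e)}\delta(u,c),\qquad
h(v,c)=1+\sum_{u:\,c\in L(uv)}\frac{\delta(u,c)}{s_{uv}}.
\]
Note that $s_e\ge1$, that $h(v,c)\le k+1$, and that $h(v,\cdot)$ sums to at most $2k+1$ over any list. Given a partial coloring, let $F(e)$ be the set of colors of $L(e)$ that appear on no arc leaving the tail of $e$.

\begin{LEM}\label{LEM:PART}
There is an absolute constant $C_1\ge2$ such that the following holds with $K=\log^{C_1}k$. If all lists have size $k+1$, then there are a partial linear $L$-coloring $\phi$ and numbers $p_u\in(0,1]$, $u\in V(D)$, with these properties.
\begin{itemize}
\item[(P1)] At most $K$ uncolored arcs enter each vertex $v$, and $\sum_{u\in N^-(v)}1/p_u\le Kk$.
\item[(P2)] At most $K/p_u$ uncolored arcs leave $u$, and $|F(e)|\ge s_e/2-K/p_u$ for each arc $e$ leaving $u$.
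\item[(P3)] For all $v$ and $c$, $\sum_{u:\,c\in F(uv)}\min\{1,1/(p_us_{uv})\}\le Kh(v,c)$.
\item[(P4)] For each vertex $w$, $\sum_e h(v_e,\phi(e))\le Kk$, where $e$ ranges over the colored arcs incident with $w$ and $v_e$ is the other end of $e$.
\end{itemize}
\end{LEM}

The proof of Lemma~\ref{LEM:PART} occupies Sections~\ref{SEC:round}--\ref{SEC:partial}. In Section~\ref{SEC:spread} we spread out the uncolored arcs by a random recoloring.

\begin{LEM}\label{LEM:SPREAD}
In the setting of Lemma~\ref{LEM:PART}, there is a partial linear $L$-coloring in which every vertex is incident with at most $K^5$ uncolored arcs.
\end{LEM}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
Let $t=2K^5$. If $C$ is large enough, we may shorten all lists to size $k+1+\lceil30t\log k\rceil$. Take the sets $R(v)$ of Lemma~\ref{LEM:RES}, and for $e=uv$ let $L'(e)$ consist of $k+1$ colors of $L(e)\setminus(R(u)\cup R(v))$. Apply Lemma~\ref{LEM:SPREAD} to $L'$.

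Each uncolored arc meets fewer than $t$ others. So we can greedily give each uncolored arc $uv$ a color of $L(uv)\cap R(u)\cap R(v)$, with different colors on arcs that meet. Each newly colored arc is a component of its color class. Hence the coloring is linear.
\end{proof}

\section{Probabilistic Preliminaries}\label{SEC:pre}
We use three standard results.

\begin{CB}
If $X$ is binomial with mean $m$ and $0\le t\le m$, then $\PR(|X-m|>t)\le2e^{-t^2/(3m)}$. If $Y_1,\dots,Y_n$ are indicator variables, $\PR(Y_i=1\mid Y_1,\dots,Y_{i-1})\le\pi_i$ for constants $\pi_i$, and $\sum\pi_i\le m$, then $\PR(\sum Y_i\ge3m)\le e^{-m}$.
\end{CB}

\begin{LLL}
Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but $d\ge1$ of the others. If $4pd\le1$, then with positive probability none of them occurs.
\end{LLL}

\begin{SI}[\cite{Sidak}]
If $(X_0,\dots,X_n)$ is a centered Gaussian vector and $\tau_0,\dots,\tau_n>0$, then $\PR(|X_0|>\tau_0\mid|X_i|\le\tau_i\text{ for all }i\ge1)\le\PR(|X_0|>\tau_0)$.
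\end{SI}

The next lemma comes from the recent solution of the Koml\'os conjecture by Guo, Fang and Lu~\cite{GFL}. This formulation and its proof are due to Karingula and Lovett~\cite{KL}. We repeat the argument because they state it for finitely supported distributions.

\begin{LEM}\label{LEM:KL}
Let $P$ be a probability density on $\R^n\times\{0,1\}^s$ with mean $m$. Let $v_1,\dots,v_r\in\R^n$ satisfy $\int\min\{P(y),P(y+6v_j)\}\ge2/3$ for all $j$. Then there are signs $\epsilon_j$ such that $m+\sum\epsilon_jv_j$ lies in the convex hull of $\{P>0\}$.
\end{LEM}
\begin{proof}
We induct on $r$; the case $r=0$ is standard. Put $w=3v_r$. Let $Q(y,0)$ and $Q(y,1)$ be half the maximum and half the minimum of $P(y+w)$ and $P(y-w)$. Then $Q$ is a density with mean $(m,b)$, where $b\ge1/3$. Sorting two pairs of numbers does not increase their $\ell_1$ distance, so $Q$ satisfies the hypothesis for $v_1,\dots,v_{r-1}$.

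By induction, some point $(m+\sum_{j<r}\epsilon_jv_j,b)$ is a convex combination of points $(y,i)$ with $Q(y,i)>0$. Replace each $(y,0)$ by one of $y\pm w$ at which $P>0$. This moves the combination by $aw$ with $|a|\le2/3$. For each $(y,1)$, both $y\pm w$ are available, and these points have total coefficient $b$. They can therefore contribute any $a'w$ with $|a'|\le1/3$. Choose $a'$ so that $a+a'=\pm1/3$.
\end{proof}

For a matrix $A$, let $\gamma(A)$ be the minimum, over factorizations $A=A_1A_2$, of the largest Euclidean norm of a row of $A_1$ times the largest Euclidean norm of a column of $A_2$. We use the following immediate facts.
\begin{itemize}
\item $\gamma(A)$ is at most the largest row norm of $A$, and at most the largest column norm.
\item $\gamma(AV)$ is at most $\gamma(A)$ times the largest $\ell_1$ norm of a column of $V$.
\item Stacking $m$ matrices with $\gamma\le1$ gives a matrix with $\gamma\le\sqrt m$.
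\end{itemize}
The following bound is known when $N$ is the number of rows~\cite{Ban,MNT}. We need a local version.

\begin{LEM}\label{LEM:DISC}
If every column of $A$ has at most $N$ nonzero entries, where $N\ge2$, then some vector $\epsilon$ of signs satisfies $\|A\epsilon\|_\infty=O(\gamma(A)\sqrt{\log N})$.
\end{LEM}
\begin{proof}
We may assume that $A=A_1A_2$, where the rows of $A_1$ and the columns of $A_2$ have norm at most $1$. Let $Q=10^{-4}(I+A_2^TA_2)$, and let $g$ be a centered Gaussian vector with covariance $Q^{-1}$. Every coordinate of $Ag$ has variance at most $10^4$. Let $\tau=6+100\sqrt{2\log(20N)}$, and let $P$ be the density of $g$ conditioned on $B=\{y:\|Ay\|_\infty\le\tau\}$.

Let $v$ be $6$ times a standard basis vector, so that $v^TQv\le0.0072$. The vector $Av$ has at most $N$ nonzero entries, each of absolute value at most $6$. For $y$ drawn from $P$, \v{S}id\'ak's Inequality gives
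\[
\PR(y+v\notin B)\le2Ne^{-(\tau-6)^2/(2\cdot10^4)}=0.1\quad\text{and}\quad\mathbb E|v^TQy|\le(v^TQv)^{1/2}<0.09.
\]
If $y,y+v\in B$, then $P(y+v)/P(y)\ge1-|v^TQy|-v^TQv/2$. Hence $\int\min\{P(y),P(y+v)\}\ge0.8$. Since $P$ has mean zero and $B$ is convex, Lemma~\ref{LEM:KL} gives a sign vector in $B$.
\end{proof}

\section{Reserving Colors}\label{SEC:reserve}
\begin{proof}[Proof of Lemma~\ref{LEM:RES}]
We construct arc sets $E(D)=E_0\supsetneq E_1\supsetneq\cdots$, ending with the empty set, and color sets $Q_0,Q_1,\dots$. Given $E_i\neq\emptyset$, put each color into $Q_i$ independently with probability $2t/\ell$. Call an arc \emph{good} if every arc sharing an end with it, itself included, has between $t$ and $3t$ colors of $Q_i$ in its list. An arc fails to be good with probability at most $8ke^{-t/6}<1/10$. Fix $Q_i$ so that the set $B_0$ of arcs of $E_i$ that are not good has size at most $|E_i|/10$.

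Start with $B=B_0$. While some vertex has more than three quarters, but not all, of its arcs of $E_i$ in $B$, \emph{process} it by adding the rest to $B$. Consider the number of incidences between arcs of $B$ and unprocessed vertices. It is initially $2|B_0|$. A step that adds $j$ arcs destroys at least $3j$ such incidences and creates at most $j$. Thus finally $|B|\le2|B_0|<|E_i|$, and we put $E_{i+1}=B$.

Let $R(v)$ be the union of the sets $Q_i$ for which $v$ is incident with an arc of $E_i\setminus E_{i+1}$. For each such $i$, the degree of $v$ in $E_{i+1}$ is at most three quarters of its degree in $E_i$. So there are at most $1+\log_{4/3}(2k)\le5\log k$ such indices. As the arcs of $E_i\setminus E_{i+1}$ are good, each of these sets $Q_i$ meets every list at $v$ in at most $3t$ colors. This gives the upper bound. Finally, an arc $uv\in E_i\setminus E_{i+1}$ has $Q_i\subseteq R(u)\cap R(v)$, which gives the lower bound.
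\end{proof}

\section{Rounding}\label{SEC:round}
In Sections~\ref{SEC:round}--\ref{SEC:partial}, let $\beta=1/\log k$ and $\eta=\beta^{C_0}$. We write $\Ot(s)$ for a quantity of absolute value at most $s(\log k)^{O(1)}$, where the exponent does not depend on $C_0$. We choose $C_0$ last, so large that every $\Ot(\eta)$ term that occurs is at most $\beta^3$ in absolute value.

The exponents in the conclusion of a lemma may depend on those in its hypotheses. This is not circular. The lemmas are nested to bounded depth, and whenever we iterate, the bound on the error added in one iteration uses only that the earlier errors are small.

A matrix is \emph{local} if each column has $k^{O(1)}$ nonzero entries. A \emph{test system} on a finite set $J$ consists of $\Ot(1)$ local matrices with columns indexed by $J$, together with vectors in $[0,1]^J$, called \emph{counters}, that form the rows of a local matrix. For nonnegative vectors $\xi$ and $p$, we write $\xi\approx p$ if every matrix $A$ and every counter $a$ of the system satisfy
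\[
\|A(\xi-p)\|_\infty=\Ot(\gamma(A))\quad\text{and}\quad a\cdot\xi=(1+\Ot(\eta))\,a\cdot p+\Ot(1/\eta).
\]
\emph{A conclusion involving $\approx$ is asserted for any test system prescribed in advance.} The relation survives $\Ot(1)$ additions, compositions, and multiplications by positive scalars of size $\Ot(1)$.

Tests can also be pulled back. Let $V,V_+,V_-$ be nonnegative local matrices with column sums $\Ot(1)$. By using the matrices $AV$, and the vectors $aV$ scaled down to counters, we can make $\xi\approx p$ imply $V\xi\approx Vp$. In the same way, we can make it imply $x'\approx x$ whenever
\begin{equation}\label{EQ:pull}
x'-x=(V_+-V_-)(\xi-p)\quad\text{and}\quad V_\pm p\le\Ot(1)\,x.
\end{equation}
We do this freely.

\begin{LEM}\label{LEM:ROUND}
For every $p\in[0,1]^J$, there is $\xi\in\{0,1\}^J$ that vanishes where $p$ does and satisfies $\xi\approx p$.
\end{LEM}
\begin{proof}
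We round one binary digit at a time, as in~\cite{LSV}. After an arbitrarily small decrease, all coordinates of $p$ are dyadic rationals. Suppose that all coordinates of the current vector $p'$ are multiples of $2^{-s}$, and let $J'$ index the odd multiples. A counter $a$ restricted to $J'$ has squared norm at most $2^sa\cdot p'$.

Restrict all tests to $J'$, normalize each matrix to have $\gamma\le1$ and each nonzero counter to have norm $1$, and stack them. Change the coordinates in $J'$ by $\pm2^{-s}$, with signs from Lemma~\ref{LEM:DISC}. Then $Ap'$ changes by $\Ot(2^{-s}\gamma(A))$ in each coordinate, and $\sqrt{a\cdot p'}$ changes by $\Ot(2^{-s/2})$. Summing over $s$ gives the matrix bounds and $a\cdot\xi=a\cdot p+\Ot(1+\sqrt{a\cdot p})$. This suffices because $\sqrt x\le\eta x+1/\eta$.
\end{proof}

The sequential step in the next proof is a familiar way to round fractional matchings online (see, for example,~\cite{BSVW}).

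\begin{LEM}\label{LEM:MATCH}
Let $J$ be a set of items, each using between one and three resources. Let $z\ge0$ be weights on $J$ such that the items using any one resource have total weight at most $1/50$. Then there is $\xi\in\{0,1\}^J$ that vanishes where $z$ does, selects no two items sharing a resource, and satisfies $\xi\approx z$.
\end{LEM}
\begin{proof}
Let $N=\Ot(1)$ be a large integer. Replace each item $f$ by $N$ copies, each with value $z_f$, and apply Lemma~\ref{LEM:ROUND}. Include among the tests the incidence matrix of resources and copies, which has $\gamma\le\sqrt3$. Keep the selected copies and give each weight $1/N$. We may arrange that these weights, summed over the copies of each item, are $\approx z$. Each resource is used by at most $N/50+\Ot(1)\le N/12$ kept copies, since this $\Ot(1)$ term does not depend on $N$.

Call two copies \emph{neighbors} if they share a resource. Each copy has at most $N/4$ neighbors. So we can partition the copies into $N^2$ classes in which no two members are neighbors or have a common neighbor.

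Process the classes in turn. If $w$ is the current weight vector, round it on the current class to $\xi$ by Lemma~\ref{LEM:ROUND}. For each $f$ in the class, multiply the weight of each unprocessed neighbor by $(1-\xi_f)/(1-w_f)$. Inductively, unprocessed weights are at most $N^{-1}(1-2/N)^{-N/4}\le2/N$. The change therefore has the form~\eqref{EQ:pull}, and we may arrange that the new weight vector is $\approx w$. At the end all weights are $0$ or $1$, and no two neighbors have weight $1$.
\end{proof}

\section{Reweighting a Fractional Coloring}\label{SEC:weight}
From now on all lists have size $k+1$. A \emph{node} is a pair $(v,c)$, where $c$ is in the list of an arc incident with $v$. Each node has an \emph{out-slot} $(v,c)^+$ and an \emph{in-slot} $(v,c)^-$. Arcs, out-slots and in-slots are the three \emph{types} of \emph{points}. For each arc $e=uv$ and each $c\in L(e)$, there is a \emph{triple} $\{e,(u,c)^+,(v,c)^-\}$, with tail $u$ and color $c$. Every point lies in at most $k+1$ triples, and any two points lie in at most one.

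A \emph{weighting} $x$ assigns a nonnegative weight $x_f$ to each triple $f$. The \emph{load} of a point $w$ is $x(w)=\sum_{f\ni w}x_f$. Some triples may be \emph{marked}, and $x^*(w)$ denotes their contribution to $x(w)$. In this section, $\mu=O(\eta^2)$, and every given weighting has weights $\Ot(\mu)$ and loads $\Ot(1)$.

\begin{LEM}\label{LEM:CORR}
Let $x$ be a weighting, and let $I$ be a set of points meeting each triple of positive weight at most once. Given a test system on the triples, there is a test system on $I$ such that, for every nonnegative $r\approx\one$, some weighting $x'\approx x$ satisfies the following.
\begin{itemize}
\item[(a)] If $f$ contains $w\in I$, then $x'_f=r_wx_f$. Otherwise $x'_f=(1+\Ot(\eta))x_f$.
\item[(b)] The load and the marked load of each point $v\notin I$ change by $\Ot(\eta)$.
\item[(c)] The load of $v\notin I$ changes by only $\Ot(\mu)$ if the triples at $v$ that avoid $I$ have total weight at least $1/10$, or carry all of its load.
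\end{itemize}
\end{LEM}
\begin{proof}
Let $\bar x$ be the restriction of $x$ to the triples avoiding $I$. For $v\notin I$ and $w\in I$, let $B(v,w)$ be the weight of the triple containing both, or $0$ if there is none. Define $B^*$ in the same way from the marked triples. For distinct $v,v'\notin I$, define $\bar B(v,v')$ in the same way from $\bar x$, and put $\bar B(v,v)=0$. All rows and columns of these matrices have norm $\Ot(\sqrt\mu)$.

Let $\Theta$ be diagonal, with entry $1/\bar x(v)$ if $\bar x(v)\ge1/10$ and entry $0$ otherwise. We use the tests $B$, $B^*$ and $\bar B\Theta B$. The first two have $\gamma=\Ot(\eta)$. The factorization $\bar B\cdot\Theta B$ shows that the third has $\gamma=\Ot(\mu)$.

Put $g=B(r-\one)$ and $\theta=\Theta g$, so all entries of $g$ and $\theta$ are $\Ot(\eta)$. Define $x'$ by (a) on triples meeting $I$, and by $x'_f=x_f(1-\sum_{v\in f}\theta(v))$ on the others. Then (a) and (b) hold. For $v\notin I$,
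\[
x'(v)-x(v)=\big(g(v)-\bar x(v)\theta(v)\big)-\big(\bar B\Theta B(r-\one)\big)(v).
\]
The second term is $\Ot(\mu)$, and the first vanishes in both cases of (c).

Finally, $x'-x=(V_+-V_-)(r-\one)$, where $V_+(f,w)$ is $x_f$ for $w\in f$ and $0$ otherwise, and $V_-(f,w)=\bar x_f\sum_{v\in f\setminus I}(\Theta B)(v,w)$. Column $w$ of either matrix sums to at most $2x(w)$, and $V_\pm\one\le\Ot(1)x$. So~\eqref{EQ:pull} applies, and we add the pulled-back tests.
\end{proof}

\begin{LEM}\label{LEM:HALF}
Let $W$ be the set of points of one type. Suppose we are given $\Ot(1)$ pairs $(x,b)$, where $x$ is a weighting and $b\in[-1,1]^W$. Then there are signs $\epsilon_w$, $w\in W$, and for each pair a weighting $x'\approx x$, such that the following hold with $r_w=1+b_w\epsilon_w$.
\begin{itemize}
\item[(a)] For $w\in W$, we have $x'(w)=r_wx(w)+\Ot(\mu)$, and $x'_f=(1+\Ot(\eta))r_wx_f$ for all $f\ni w$.
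\item[(b)] For $v\notin W$, the load and the marked load change by $\Ot(\eta)$. The load changes by only $\Ot(\mu)$ if $x(v)\ge1/4$.
\end{itemize}
\end{LEM}
\begin{proof}
Apply Lemma~\ref{LEM:ROUND} to the constant vector $1/2$ on $W$, testing with the matrices $B$ of the previous proof for $I=W$. This gives a partition $W=W_1\cup W_2$ such that, in each given weighting, each $v\notin W$ has load $x(v)/2+\Ot(\eta)$ through each part.

For $I=W_1$ and then $I=W_2$, round the constant vector $1/2$ on $I$ to $\xi$, put $\epsilon=2\xi-\one$ on $I$, and apply Lemma~\ref{LEM:CORR} to each current weighting. Since $r_w-1=2b_w(\xi_w-1/2)$, we can ensure $r\approx\one$ for the required tests by separating the positive and negative parts of $b$.

In both rounds, a point $v\notin W$ with $x(v)\ge1/4$ has load at least $1/8-\Ot(\eta)$ avoiding $I$, and a point of $W\setminus I$ shares no triple with $I$. So Lemma~\ref{LEM:CORR}(c) applies to these points.
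\end{proof}

\begin{LEM}\label{LEM:SPLIT}
Let $x$ be a weighting with loads at most $2$. There are a partition of the points into $T=O(1/\beta)$ classes and weightings $z^\circ\approx x$ and $y^\circ\approx x$ with the following properties.
\begin{itemize}
\item[(a)] $z^\circ$ is supported on triples inside one class, and $z^\circ\le\Ot(1)x$.
\item[(b)] $y^\circ$ is supported on triples meeting three classes, and $y^\circ\le(1+O(\beta))x$.
\item[(c)] In both weightings, the load and the marked load of each point $v$ are within $\Ot(\eta)$ of those in $x$. The load is within $\Ot(\mu)$ if $x(v)\ge1/3$.
\item[(d)] In $y^\circ$, each point has load $O(\beta)$ through any one class other than its own.
\end{itemize}
\end{LEM}
\begin{proof}
Let $T$ be the power of two with $1/\beta\le T<2/\beta$. Apply Lemma~\ref{LEM:HALF} $\log_2T$ times to each type. Each time, replace every current weighting by the two obtained with $b\equiv1$ and $b\equiv-1$. Classify each point by its sequence of signs, and identify these sequences with $1,\dots,T$.

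We obtain weightings $x^{ijl}\approx x$, supported on the triples whose arc, out-slot and in-slot lie in classes $i,j,l$ respectively. There they equal $(1+\Ot(\eta))T^3x$. Each point of the appropriate class has $T$ times its original load and marked load, up to errors as in (c); the halvings magnify errors by a factor of at most $T^3$. Take
\[
z^\circ=\frac1T\sum_ix^{iii},\qquad y^\circ=\frac1{T(T-1)(T-2)}\sum_{i,j,l\text{ distinct}}x^{ijl}.
\]
A point is in the appropriate class for one term of the first sum and for $(T-1)(T-2)$ terms of the second. Of the latter, $2(T-2)$ involve any given other class. Properties (a)--(d) follow.
\end{proof}

\section{Coloring the Tails in Batches}\label{SEC:partial}
A \emph{matching} $M$ is a set of disjoint triples. Regard the triple $\{uv,(u,c)^+,(v,c)^-\}$ as an arc from node $(u,c)$ to node $(v,c)$. Then $M$ splits the nodes into directed cycles and directed paths, possibly trivial. If there are no cycles, then $M$ is a partial linear $L$-coloring.

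An uncovered in-slot belongs to the first node of a path, and we say that it \emph{leads to} the out-slot of the last node. A triple is \emph{closing} if its in-slot leads to its own out-slot. Each slot lies in at most one closing triple. Let $\cl_M(x,e)$ be the total weight in $x$ of the closing triples containing the arc $e$. As in~\cite{LP}, we will show that closing triples are rare.

Put $\delta(w)=0$ if $w$ is an arc, and $\delta(w)=\delta(u,c)$ if $w=(u,c)^+$. For $U\subseteq V(D)$, let $S(U)$ consist of the arcs leaving vertices of $U$ and the out-slots at vertices of $U$.

\subsection{One batch}

\begin{LEM}\label{LEM:BATCH}
Let $M$ be a matching that covers no point of $S=S(U)$, and let $1/(k+1)\le\mu=O(\eta^2)$. Let $x$ and $y$ be weightings with weights at most $\mu$ and loads at most $2$ that vanish on triples meeting $M$. Suppose that $x$ is supported on triples with tail in $U$. Mark the triples whose in-slot leads to a point of $S$, and suppose that
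\begin{itemize}
\item $x(w)=1-\delta(w)+\Ot(\mu+\eta\delta(w))$ for all $w\in S$;
\item in $x$, in-slots have load at most $3\beta$ and out-slots have marked load at most $3\beta$;
\item $\cl_M(x,e)=\Ot(\mu/\eta)$ for every arc $e$.
\end{itemize}
Then there is $\sigma\in[0,1]$, depending only on $k$ and $\mu$, such that the following holds for any test systems on the triples and on $S$. There is a set $M'$ in the support of $x$, some of whose triples are declared \emph{spoiled}, such that $M\cup M'$ is a matching, each of its new cycles contains a spoiled triple, and:
\begin{itemize}
\item[(i)] $\one_{M'}\approx\sigma x$.
\item[(ii)] If $\Lambda$ is the set of points of $S$ in no unspoiled triple of $M'$, then every counter $a$ on $S$ satisfies
$a\cdot\one_\Lambda=(1+\Ot(\eta))\,a\cdot\delta+\Ot(\mu\eta^{-2}\,a\cdot\one+1/\eta)$.
\item[(iii)] $\cl_{M\cup M'}(y,e)\le\cl_M(y,e)+\Ot(\mu/\eta)$ for every arc $e$.
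\end{itemize}
\end{LEM}
\begin{proof}
Let $\rho=1/100$, $q_i=(1-\rho)^i$ and $\nu_i=\mu(1+C_2\beta)^i/q_i$, where $C_2$ is a large absolute constant. Let $n$ be least with $\nu_n\ge\eta^2$. Then $n=O(\log k)$, $\nu_iq_i=\Theta(\mu)$ for $i\le n$, and $q_n=O(\mu\eta^{-2})$.

We enlarge the matching in \emph{sweeps} $i=0,\dots,n-1$. Before sweep $i$ we have a set $S_i\subseteq S$ of uncovered \emph{live} points and a weighting $x^i\le(\nu_i/\mu)x$. It is supported on triples with a live arc, a live out-slot and an uncovered in-slot. Initially $S_0=S$ and $x^0=x$. We maintain the following.
\begin{itemize}
\item[(I1)] $x^i(w)=1-\delta(w)+\Ot(\nu_i+\eta\delta(w))$ for live $w$. In $x^i$, loads of in-slots and marked loads of out-slots are at most $3\beta+\Ot(\eta)$.
\item[(I2)] $x^i\approx q_ix$ and $\one_{S_i}\approx q_i\one$. On $S$, we test with the given counters $a$ and their coordinatewise products with $\delta$.
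\item[(I3)] For the current matching, $\cl(x^i,e)=\Ot(\nu_i/\eta)$ for every arc $e$.
\end{itemize}

\medskip\noindent\emph{A sweep.}
Apply Lemma~\ref{LEM:SPLIT} to $x^i$, with $\nu_i$ in place of $\mu$, obtaining classes $I_1,\dots,I_T$. Put $z=\rho(1-\nu_i/\eta)z^\circ$ and $\hat x=(1-\rho)y^\circ$. By (I1), each live point $w$ satisfies
\begin{equation}\label{EQ:gap}
0\le\rho-z(w)=(1+\Ot(\eta))\rho\,\delta(w)+\Ot(\nu_i/\eta).
\end{equation}
Here and below we use the finer load estimates when $\delta(w)\le1/2$. Otherwise an error $\Ot(\eta)$ is $\Ot(\eta\delta(w))$. In $z$, loads of in-slots and marked loads of out-slots are at most $4\rho\beta$.

The sweep has steps $s=1,\dots,T$. In step $s$, apply Lemma~\ref{LEM:MATCH} to the following items: the triples inside $I_s$ with positive weight in $z$, and a singleton $\{w\}$ of weight $\rho-z(w)$ for each live $w\in I_s$. An item uses as resources its arc, if it has one, and the paths of the current matching on which its slots lie. Each resource has total weight at most $2\rho$.

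Add the chosen triples to the matching, and declare spoiled those that were closing just before the step. Each path is used at most once, so every new cycle contains a spoiled triple. All points of chosen items cease to be live.

For $w\in I_s$, let $p_w$ be the total weight of the items containing $w$, and let $\xi_w$ indicate whether one of them was chosen. Thus $p_w=\rho$ for points that were live. By prescribing the appropriate tests, we ensure that $r_w=(1-\xi_w)/(1-p_w)$ satisfies $r\approx\one$ as required by Lemma~\ref{LEM:CORR} for $\hat x$ and $I_s$. Replace $\hat x$ by the weighting that lemma gives.

During the sweep, the weights of $\hat x$ grow by a factor of at most $2$. So by Lemma~\ref{LEM:SPLIT}(d), a live point $w\notin I_s$ with $\delta(w)\le1/2$ has only $O(\beta)$ of its load through $I_s$, and Lemma~\ref{LEM:CORR}(c) applies to it.

Let $x^{i+1}$ be the final $\hat x$. Each point is rescaled in exactly one step. For a surviving live point, the factor $1/(1-\rho)$ cancels the factor $1-\rho$ in the definition of $\hat x$. For an in-slot, the factor is at most $1/(1-4\rho\beta)$. Hence (I1) persists, and
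\[
x^{i+1}\le(1-\rho)(1+O(\beta))(1-\rho)^{-2}x^i\le(\nu_{i+1}/\nu_i)\,x^i.
\]
Also $x^{i+1}\approx(1-\rho)x^i$, and the points that cease to be live have indicator $\approx\rho\one_{S_i}$. This gives (I2). The triples chosen in the sweep have indicator $\approx z\approx\rho(1-\nu_i/\eta)q_ix$. So (i) holds with $\sigma=\sum_{i<n}\rho(1-\nu_i/\eta)q_i$.

\medskip\noindent\emph{Closing triples.}
Suppose that $f$ becomes closing in some step. Each path is used at most once. So before the step, the in-slot and out-slot of $f$ lay on distinct paths $P$ and $Q$, and the triple $f'$ from the last node of $P$ to the first node of $Q$ was chosen. The map $f\mapsto f'$ is injective. Therefore the increase in $\cl(x^i,e)/\nu_i$ is bounded by the counter on the items with $a_{f'}=x^i_f/\nu_i$ for $f\ni e$, and these counters form a local matrix.

Since $z\le\Ot(\nu_i)$, we have $a\cdot z=\Ot(1)$, and so the increase is $\Ot(1/\eta)$. As $x^{i+1}/\nu_{i+1}\le x^i/\nu_i$, this proves (I3), which moreover holds at every step of sweep $i$.

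For (iii), let $W_i(e)$ be the sum of $y_f/\mu$ over the triples $f\ni e$ whose in-slot leads to a live out-slot before sweep $i$. Then $W_0(e)\le2/\mu$. An in-slot that leads to an out-slot which is not live continues to do so for as long as it is uncovered. So no triple can begin to contribute to $W_i(e)$.

The contributing triples have different colors, so they lead to different live out-slots $w$. In the step for $w$, the items at $w$ other than marked triples have total weight at least $\rho(1-4\beta)$. If one of them is chosen, the corresponding triple stops contributing. Indeed, its path then ends at $w$, which is no longer live, or at an out-slot outside $S$. Give these items the coefficient $y_f/\mu$ in a counter for $e$. These counters form a local matrix, since only one in-slot leads to $w$ at the start of the sweep. We obtain
\[
W_{i+1}(e)\le(1-\rho+O(\beta))W_i(e)+\Ot(1/\eta),\quad\text{and hence}\quad W_i(e)=\Ot(q_i/\mu+1/\eta).
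\]
Only triples contributing to $W_i(e)$ can have $z_{f'}>0$ in sweep $i$. So the counter with $a_{f'}=y_f/\mu$ for $f\ni e$ has $a\cdot z=\Ot(\nu_iW_i(e))=\Ot(1)$. Thus $\cl(y,e)$ increases by $\Ot(\mu/\eta)$ in each step, which proves (iii).

\medskip\noindent\emph{Proof of (ii).}
A point is in $\Lambda$ exactly when it is in $S_n$, in a chosen singleton, or in a spoiled triple. By~\eqref{EQ:gap} and (I3), in the step for a live point $w$, the singleton and the closing triples at $w$ have total weight $(1+\Ot(\eta))\rho\delta(w)+\Ot(\nu_i/\eta)$. Pull the counters $a$ back to these items and use (I2). This gives
\[
a\cdot\one_\Lambda=\sum_{i<n}q_i\Big((1+\Ot(\eta))\rho\,a\cdot\delta+\Ot(\nu_i/\eta)\,a\cdot\one\Big)+\Ot(q_n\,a\cdot\one+1/\eta).
\]
Now (ii) follows from $\sum_{i<n}\rho q_i=1-q_n$, $\nu_iq_i=O(\mu)$ and $q_n=O(\mu\eta^{-2})$.
\end{proof}

\subsection{All batches}

\begin{proof}[Proof of Lemma~\ref{LEM:PART}]
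Let $p_j=(1-\beta)^j$ and $\mu_j=(1+\beta^2)^j/(p_j(k+1))$. Let $m$ be least with $\mu_m\ge\eta^2$. Then $m=O(\log^2k)$, and $\mu_j=\Theta(1/(p_jk))$ for $j\le m$. In particular, $p_mk=\Theta(\eta^{-2})$. We fix in advance families of counters on the vertices, the points and the triples; they are listed at the end of the proof.

Start with $U_0=V(D)$, $M_0=\emptyset$ and $x_0\equiv1/(k+1)$. We construct decreasing sets $U_j$, increasing matchings $M_j$ that cover no point of $S(U_j)$, and weightings $x_j\le\mu_j$ supported on triples that avoid $M_j$ and have their tail in $U_j$. We maintain the following.
\begin{itemize}
\item[(J1)] $x_j(w)=1-\delta(w)+\Ot(\mu_j+\eta\delta(w))$ on $S(U_j)$, and $x_j(w)\le1+\Ot(\mu_j)$ on in-slots.
\item[(J2)] $\cl_{M_j}(x_j,e)=\Ot(\mu_j/\eta)$ for every arc $e$.
\item[(J3)] $\one_{U_j}\approx p_j\one$, and $a\cdot(\one_{M_j}+x_j)\le(1+\Ot(\eta))\,a\cdot x_0+\Ot(1/\eta)$ for each counter $a$ on the triples.
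\end{itemize}

\medskip\noindent\emph{Choosing a batch.}
For $j<m$, choose $U\subseteq U_j$ by applying Lemma~\ref{LEM:ROUND} to the constant vector $\beta$, and put $U_{j+1}=U_j\setminus U$. Write $x_j=x+y$, where $x$ is the part with tails in $U$. Mark the triples whose in-slot leads to $S(U)$.

The triples at an in-slot have distinct tails. The in-slots of the triples of positive weight at an out-slot lead to out-slots at distinct vertices. So the loads $x(w)$ of in-slots and the marked loads $x_j^*(w)$ of out-slots are obtained from $\one_U$ by local matrices with row norms $O(\sqrt{\mu_j})$. We include these matrices among the tests, and so all these quantities are at most $\beta+\Ot(\eta)$. For an in-slot $w$, write $b_w=x(w)$.

Apply Lemma~\ref{LEM:HALF} to the in-slots, with the pairs $(x,\one)$, $(y,-b/(1-b))$ and $(y,-\one)$. Let $Z^+$ and $Z^-$ be the sign classes, and let $x'$ and $y'$ be the first two resulting weightings. Then $x'$ uses only in-slots of $Z^+$, where $x'(w)=2b_w+\Ot(\mu_j)$. The multipliers producing $y'$ from $y$ are
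\[
\frac{1-2b_w}{1-b_w}\ \text{ on }Z^+\qquad\text{and}\qquad\frac1{1-b_w}\ \text{ on }Z^-.
\]
The third pair shows that each $w\in S(U_{j+1})$ has load $y(w)/2+\Ot(\eta)$ through $Z^-$ in $y$. So if $\delta(w)\le1/2$, it has load at least $1/10$ through $Z^-$ in $y'$.

\medskip\noindent\emph{Coloring the batch.}
Apply Lemma~\ref{LEM:BATCH} with $\mu=3\mu_j$, and with $x'$ and $x_j$ in the roles of $x$ and $y$. Put $M_{j+1}=M_j\cup M'$. For $w\in Z^+$, let $\xi_w$ indicate whether $M'$ covers $w$, and put $r_w=(1-\xi_w)/(1-\sigma x'(w))$. By part (i), we may ensure that $r\approx\one$ as required by Lemma~\ref{LEM:CORR} for $y'$ and $I=Z^+$. Let $x_{j+1}$ be the weighting that lemma gives. Its part (c) applies to all of $Z^-$, and to the points of $S(U_{j+1})$ with $\delta\le1/2$.

Since $r_w\le(1+\Ot(\mu_j))/(1-2b_w)$ on $Z^+$, every in-slot $w$ satisfies
\[
x_{j+1}(w)\le\frac{x_j(w)-b_w}{1-b_w}+\Ot(\mu_j)=1+\frac{x_j(w)-1}{1-b_w}+\Ot(\mu_j).
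\]
The weights at $w$ grow by a factor of at most $(1+\Ot(\eta))/(1-b_w)\le\mu_{j+1}/\mu_j$. This gives $x_{j+1}\le\mu_{j+1}$ and (J1). Together with part (iii), it also gives (J2). Finally, (J3) follows from $\one_{U_{j+1}}\approx(1-\beta)\one_{U_j}$, $\one_{M'}\approx\sigma x$ and $x_{j+1}\approx y$.

\medskip\noindent\emph{The coloring.}
Delete all spoiled triples from $M_m$, and let $\phi$ be the resulting partial linear coloring. Put $U_{m+1}=\emptyset$, and put $p_u=p_j$ for $u\in U_j\setminus U_{j+1}$. Let $\Lambda$ be the set of arcs and out-slots not covered by $\phi$. If $a$ is the restriction of one of our counters to $S(U_j\setminus U_{j+1})$, then
\begin{equation}\label{EQ:lost}
a\cdot\one_\Lambda=(1+\Ot(\eta))\,a\cdot\delta+\Ot\Big(\eta^{-2}\Big(\frac{a\cdot\one}{p_jk}+1\Big)\Big).
\end{equation}
This is Lemma~\ref{LEM:BATCH}(ii) when $j<m$, and it is trivial when $j=m$.

Let $K=\eta^{-3}$. We now name the counters and verify (P1)--(P4). Each family is local, and none depends on the choices made above.

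For (P1), use the indicator of $N^-(v)$. By (J3), $|N^-(v)\cap U_j|=O(p_jk)$, and summing over $j$ gives the second claim. The first follows by applying~\eqref{EQ:lost} to the indicator of the arcs entering $v$ and summing over $j$.

For (P2), apply~\eqref{EQ:lost} to the indicator of the arcs leaving $u$, and to the indicator of $\{(u,c)^+:c\in L(e)\}$. The latter has $a\cdot\delta=s_e$ and $a\cdot\one_\Lambda=|F(e)|$.

For (P3), fix $v$, $c$ and $j$. For each $u$ with $c\in L(uv)$, put $\alpha_u=\min\{1,1/(p_js_{uv})\}$. Applying (J3) to the counter with entries $\alpha_u\delta(u,c)$ gives
\[
\sum_{u\in U_j}\alpha_u\delta(u,c)\le2h(v,c)+\Ot(1/\eta).
\]
Now apply~\eqref{EQ:lost} to the counter with entries $\alpha_u$ on the out-slots $(u,c)^+$. The tails in $U_j\setminus U_{j+1}$ thus contribute at most $3h(v,c)+\Ot(\eta^{-2})$ to the sum in (P3). Sum over $j$, and recall that $h\ge1$.

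For (P4), give the triple with arc $e$ and color $c$ the coefficient $h(v_e,c)/(k+1)$, for each arc $e$ incident with $w$. This counter has $a\cdot x_0\le2k(2k+1)/(k+1)^2\le4$, so (J3) applies.
\end{proof}

\section{Spreading the Uncolored Arcs}\label{SEC:spread}
\begin{proof}[Proof of Lemma~\ref{LEM:SPREAD}]
Take $\phi$ from Lemma~\ref{LEM:PART}; the sets $F(e)$ always refer to $\phi$. Let $\ell_u\le K/p_u$ be the number of uncolored arcs leaving $u$. Independently, each vertex $u$ colors these arcs one at a time, paying attention only to the arcs leaving $u$.

To color $e$, it \emph{draws} a uniformly random color $c\in L(e)$ and gives it to $e$. If another arc $e'$ leaving $u$ had color $c$, then $u$ makes a second draw. It gives $e'$ a uniformly random color of $L(e')$ that is on no arc leaving $u$. We say that a draw of the color $c$ for an arc with head $v$ \emph{hits} the node $(v,c)$.

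Each step adds one color to the set used on arcs leaving $u$, and removes none. So if $i$ uncolored arcs remain, the second draw is from a subset of $F(e')$ of size at least $\max\{i,|F(e')|-\ell_u\}$. Given the past, any fixed arc $e'$ is displaced with probability at most $1/k$. Hence the conditional probability that the second draw gives $c\in F(e')$ to $e'$ is at most $1/(k\max\{i,|F(e')|-\ell_u\})$. These bounds sum over $i$ to at most
\[
\frac{K^2}{k}\min\Big\{1,\frac1{p_us_{e'}}\Big\}.
\]
Indeed, if $p_us_{e'}\ge8K$, then (P2) gives $|F(e')|-\ell_u\ge s_{e'}/4$. Otherwise we use $\sum_i1/i\le\log(3k)\le K/8$. By (P1) and (P3), the bounds for all first and second draws to hit a given node $(v,c)$ therefore sum to at most
\begin{equation}\label{EQ:hit}
K/k+K^3h(v,c)/k\le2K^3h(v,c)/k.
\end{equation}

All arcs are now colored. Call an arc \emph{new} if it received a drawn color, and \emph{old} otherwise. Simultaneously uncolor
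\begin{itemize}
\item each old arc $uv$ of color $c$ for which $(u,c)$ or $(v,c)$ is hit, and
\item each new arc $uv$ of color $c$ for which $(u,c)$ is hit, or $(v,c)$ is hit by a vertex other than $u$.
\end{itemize}
The arcs leaving any vertex have distinct colors. A remaining new arc is the only arc of its color incident with its head. The old arcs are colored as in $\phi$. So the result is a partial linear $L$-coloring.

Fix a vertex $w$, and consider three counts:
\begin{itemize}
\item $X_w$, the number of draws that hit a node at $w$;
\item $Y_w$, the number of draws that hit a node $(v_e,\phi(e))$ appearing in (P4) for $w$;
\item $Z_w$, the number of draws by $w$ that hit a node also hit by another vertex.
\end{itemize}
At most $3X_w+2Y_w+Z_w$ arcs incident with $w$ are uncolored. We bound each count by Chernoff's Bound, treating first and second draws separately.

By (P1), at most $K$ first draws contribute to $X_w$. The probability bounds for second draws sum to at most $\sum_{u\in N^-(w)}\ell_u/k\le K^2$. So $X_w\le4K^2$, except with probability $e^{-K^2}$. By~\eqref{EQ:hit} and (P4), $Y_w\le12K^4$, except with probability $2e^{-K^2}$.

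For $Z_w$, condition on the draws of all other vertices. Except with probability $ke^{-K^2}$, they hit at most $4K^2$ nodes at each out-neighbor of $w$. In that case, when $i$ uncolored arcs remain, each draw of $w$ hits one of these nodes with conditional probability at most $4K^2/i$. These bounds sum over $i$ to at most $K^3$. So $Z_w\le6K^3$, except with probability $2e^{-K^2}$.

Thus, except with probability $(k+5)e^{-K^2}$, at most $K^5$ arcs incident with $w$ are uncolored. This event depends only on the draws of vertices within distance two of $w$ in the underlying graph. It is therefore mutually independent of all but $(2k)^5$ of the corresponding events for other vertices. The Lov\'asz Local Lemma completes the proof.
\end{proof}

\section{A Counterexample to the LLAC}\label{SEC:counter}
\begin{proof}[Proof of Theorem~\ref{THM:counter}]
Let $\D=2m$. By Walecki's classical construction, $K_{2m}$ decomposes into Hamilton paths $P_1,\dots,P_m$. Every vertex is an end of exactly one of them. Let $a_i$ and $b_i$ be the ends of $P_i$. A \emph{block} is a copy of $K_{2m}$ together with a \emph{hub} adjacent to $a_1,\dots,a_m$. The vertices $b_i$ are its \emph{ports}, and each port will be incident with exactly one edge leaving the block.

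Consider any linear coloring that uses at most $m$ colors on the edges meeting a block. The clique has $m(2m-1)$ edges, so each color forms a Hamilton path in it. Each clique vertex is an end of exactly one of these paths, and its edge leaving the clique must have the color of that path. The edges from the hub to the clique have distinct colors, since two equal ones would close a cycle. So each Hamilton path has exactly one end at a port. We conclude:
\begin{itemize}
\item[($*$)] The edges leaving the block at its ports have distinct colors, and so do the edges leaving it at its hub. If an edge of the first kind and an edge of the second kind have the same color, then the block contains a path of that color joining them.
\end{itemize}

A \emph{unit} consists of four blocks, with hubs $x^j$ and ports $b_i^j$ for $1\le j\le4$, together with the edges
\[
x^1x^2\qquad\text{and}\qquad b_i^1b_i^2,\quad x^1b_i^3,\quad x^2b_i^4\qquad(2\le i\le m).
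\]
Suppose that a linear coloring uses at most $m$ colors on the edges meeting a unit, and let $\alpha$ be the color of $x^1x^2$. By ($*$), no edge $b_i^1b_i^2$ has color $\alpha$, as it would lie on a monochromatic cycle. Also by ($*$), no edge $x^1b_i^3$ or $x^2b_i^4$ has color $\alpha$. Hence the four edges leaving the unit at $b_1^1,\dots,b_1^4$ all have color $\alpha$.

A \emph{chain} is a sequence of units in which $b_1^2$ of each unit is joined to $b_1^1$ of the next. The port $b_1^1$ of the first unit and the port $b_1^2$ of the last each receive a pendant edge. If a linear coloring uses at most $m$ colors on the edges meeting a chain, then all its units have the same $\alpha$.

Let $H=K_{m,m^m}$. Give the $m$ vertices on one side disjoint lists of size $m$, and give the vertices on the other side all the transversals of these lists. Then $H$ has no proper vertex coloring from its lists. To form $G$, take a chain for each $u\in V(H)$, with one unit for each edge at $u$. For each $uv\in E(H)$, add a vertex $z_{uv}$ adjacent to the ports $b_1^3$ and $b_1^4$ of both corresponding units. The graph $G$ has maximum degree $2m$.

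Give the list of $u$ to every edge meeting the chain of $u$. In a linear coloring from these lists, the chain of $u$ has a color $\alpha_u$ from the list of $u$. For $uv\in E(H)$, we have $\alpha_u\ne\alpha_v$, since otherwise all four edges at $z_{uv}$ have the same color. This properly colors $H$ from its lists, a contradiction. Thus $lla(G)>m$.

It remains to partition $E(G)$ into $m$ linear forests. In each block, give color $i$ to $P_i$ and to the edges leaving the clique at $a_i$ and $b_i$. Give color $1$ to each edge $x^1x^2$. For $i\ge2$, color $i$ forms a single path from $x^3$ to $x^4$ in each unit. In each chain, color $1$ forms one path through the first two blocks of all its units. For each unit, it also forms a path from $x^3$ to $x^4$ through the corresponding vertex $z_{uv}$.

Finally, interchange the colors $1$ and $2$ on all edges meeting the chains of one side of $H$. The two paths through each $z_{uv}$ now have different colors, so every color class is a linear forest. Hence $la(G)=m$.
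\end{proof}

\begin{thebibliography}{99}
\bibitem{AEH} J. Akiyama, G. Exoo and F. Harary, Covering and packing in graphs III: Cyclic and acyclic invariants, \emph{Math. Slovaca} 30 (1980), 405--417.
\bibitem{Alon} N. Alon, The linear arboricity of graphs, \emph{Israel J. Math.} 62 (1988), 311--325.
\bibitem{AW} X. An and B. Wu, The list linear arboricity of planar graphs, \emph{Discuss. Math. Graph Theory} 29 (2009), 499--510.
\bibitem{Ban} W. Banaszczyk, Balancing vectors and Gaussian measures of $n$-dimensional convex bodies, \emph{Random Structures Algorithms} 12 (1998), 351--360.
\bibitem{BSVW} J. Blikstad, O. Svensson, R. Vintan and D. Wajc, Online edge coloring is (nearly) as easy as offline, \emph{Proc. STOC} 2024.
\bibitem{CDG} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel and A. M\"uyesser, New bounds for linear arboricity and related problems, arXiv:2507.20500.
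\bibitem{FFJ} A. Ferber, J. Fox and V. Jain, Towards the linear arboricity conjecture, \emph{J. Combin. Theory Ser. B} 142 (2020), 56--79.
\bibitem{GFL} S. Guo, E. X. Fang and J. Lu, Vector balancing via directional total variation, preprint, 2026.
\bibitem{Kahn} J. Kahn, Asymptotically good list-colorings, \emph{J. Combin. Theory Ser. A} 73 (1996), 1--59.
\bibitem{KL} S. R. Karingula and S. Lovett, An elementary proof of the Koml\'os conjecture, arXiv:2609.20979.
\bibitem{KP} R. Kim and L. Postle, The list linear arboricity of graphs, \emph{J. Graph Theory} 98 (2021); arXiv:1712.05006.
\bibitem{LP} R. Lang and L. Postle, An improved bound for the linear arboricity conjecture, \emph{Combinatorica} 43 (2023); arXiv:2008.04251.
\bibitem{LSV} L. Lov\'asz, J. Spencer and K. Vesztergombi, Discrepancy of set-systems and matrices, \emph{European J. Combin.} 7 (1986), 151--160.
\bibitem{MNT} J. Matou\v{s}ek, A. Nikolov and K. Talwar, Factorization norms and hereditary discrepancy, \emph{Int. Math. Res. Not.} 2020, 751--780.
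\bibitem{MR} M. Molloy and B. Reed, Near-optimal list colorings, \emph{Random Structures Algorithms} 17 (2000), 376--402.
\bibitem{SH} Y. Shi and P. Hu, The list linear arboricity of digraphs, arXiv:2512.20195.
\bibitem{Sidak} Z. \v{S}id\'ak, Rectangular confidence regions for the means of multivariate normal distributions, \emph{J. Amer. Statist. Assoc.} 62 (1967), 626--633.
\bibitem{LAC} \emph{A proof of the Linear Arboricity Conjecture for graphs with large constant maximum degree}, arXiv:2612.40224.
\end{thebibliography}

\end{document}
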